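\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathptmx}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{\Large\bf Explosion of a time-inhomogeneous diffusion\\ and the right tail of the Tracy--Widom $\beta$ laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract:} The Tracy--Widom law of index $\beta$, and more generally the law of the $k$-th largest point of the Airy$_\beta$ process, is encoded by the explosions of a Brownian particle with drift $t-x^2$. For every $\beta>0$ and $k\geq1$ we obtain the complete asymptotic expansion of its right tail, multiplicative constant included. For $k=1$ this proves the expansion conjectured by Borot and Nadal. We also expand the densities and find an equivalent of the right tail of the spiked law. The proof rests on a scaling transformation under which the particle, seen from either of its two moving equilibria, becomes asymptotically time-homogeneous.}\\

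{\small\noindent{\bf R\'esum\'e :} La loi de Tracy--Widom d'indice $\beta$, et plus g\'en\'eralement celle du $k$-i\`eme point du processus Airy$_\beta$, se lit sur les explosions d'une particule brownienne de d\'erive $t-x^2$. Pour tous $\beta>0$ et $k\geq1$, nous donnons le d\'eveloppement asymptotique complet de sa queue \`a droite, constante comprise. Pour $k=1$, cela d\'emontre une conjecture de Borot et Nadal. La preuve repose sur un changement d'\'echelle qui rend la diffusion asymptotiquement homog\`ene en temps pr\`es de chacun de ses deux \'equilibres.}

\section{Introduction}

Fix $\beta>0$ and consider a Brownian particle in the time-dependent cubic potential $x^3/3-tx$:
\begin{equation}\label{sde}
dX_t=\frac{2}{\sqrt\beta}\,dB_t+(t-X_t^2)\,dt,\qquad t\geq a.
\end{equation}
For $t>0$ the potential has a well at $\sqrt t$ and a barrier at $-\sqrt t$. A particle which escapes over the barrier reaches $-\infty$ in finite time. Since the barrier keeps growing, this is unlikely when the initial time $a$ is large. Ram\'irez, Rider and Vir\'ag \cite{RRV} showed that, for $X_a=+\infty$, the probability of explosion equals $\PP(\lambda_1>a)$. Here $\lambda_1>\lambda_2>\cdots$ is the Airy$_\beta$ process, the limit of the largest eigenvalues of the Gaussian $\beta$-ensemble, and the law of $\lambda_1$ is the Tracy--Widom $\beta$ law. Three questions arise. What is the exact equivalent of this probability as $a\to\infty$? Does it have an expansion to all orders? What happens for $\lambda_k$, that is, when $k$ successive explosions are required?

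For $\beta=1,2,4$ one can rely on the determinantal and Painlev\'e formulas of Tracy and Widom \cite{TW1,TW2}; expansions of the tails are given in \cite{BBD}. For general $\beta$, it is proved in \cite{RRV} that $\ln\PP(\lambda_1>a)\sim-\frac23\beta a^{3/2}$. Dumaz and Vir\'ag \cite{DV} applied the Girsanov formula to (\ref{sde}) and obtained
\begin{equation}\label{DV}
\PP(\lambda_1>a)=a^{-\frac{3\beta}{4}+o(1)}\,e^{-\frac23\beta a^{3/2}}.
\end{equation}
To our knowledge this is still the most precise result valid for all $\beta$. It does not say whether the factor $a^{o(1)}$ stays bounded. For the next points, Baslingker \cite{Ba} recently obtained upper tail estimates with the optimal exponential rate $\frac23k\beta a^{3/2}$, which also apply to matrices of finite size.

Much more has been predicted. By exchanging limits in the loop equations, Borot and Nadal \cite{BN} were led to conjecture that
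\begin{equation}\label{BN}
\PP(\lambda_1>a)\sim\frac{\Gamma(\beta/2)}{2\pi\,(4\beta)^{\beta/2}}\;a^{-\frac{3\beta}4}\,
\exp\Big(-\frac23\beta a^{3/2}+\frac\beta2\sum_{m\geq1}R_m(2/\beta)\,a^{-3m/2}\Big)
\end{equation}
to all orders, with polynomials $R_m$. The leading term was also predicted by Forrester \cite{Fo}, from the density of eigenvalues outside the limiting spectrum.

In this paper we prove (\ref{BN}) for every $\beta>0$, and we extend it to every $k$. The leading term is
\begin{equation}\label{lead}
\PP(\lambda_k>a)\underset{a\to\infty}{\sim}\frac{\Gamma_{k,\beta}}{(4\beta a^{3/2})^{\beta k^2/2}}\;e^{-\frac23k\beta a^{3/2}},
\quad\mbox{with}\quad
\Gamma_{k,\beta}:=\prod_{j=1}^k\frac{\Gamma\big(\frac{j\beta}2\big)\,\Gamma\big(1+\frac{(j-1)\beta}2\big)}{2\pi}.
\end{equation}
All corrections are polynomials in $k$ and $2/\beta$ with rational coefficients, produced by a single recursion. Note that the power of $a$ is quadratic in $k$, so that the explosions are not asymptotically independent at this level of precision. Throughout, $\beta$ and $k$ are fixed, and no uniformity in these parameters is claimed.

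Our starting point is an idea of Gradinaru and Offret \cite{GO}. They study a Brownian motion whose drift is a power of $x$ times a power of $t$. They choose a change of time $\varphi$ for which $X_{\varphi(s)}/\sqrt{\varphi'(s)}$ is asymptotically time-homogeneous, and they read the behaviour of $X$ on the limiting diffusion. Equation (\ref{sde}) is not in their class. However, its linearisations at the well and at the barrier have drifts $\mp2\sqrt t\,x$, which are instances of their attractive and repulsive cases. Their transformation therefore yields two Ornstein--Uhlenbeck processes. The two Gamma functions in each factor of $\Gamma_{k,\beta}$ come from these processes, one from the well and one from the barrier.

Convergence in distribution, as used in \cite{GO}, gives no information on exponentially small probabilities. We expand instead the backward equation to all orders around each of the two limiting generators, and we connect these expansions through the three remaining regions. The connection requires only the leading coefficients, because the formal solutions turn out to be unique up to a constant factor. A Lyapunov function then shows that the resulting approximate solution is close to the true one. This last estimate may lose a fixed power of $a$, since the approximation is of arbitrary order.

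Several ingredients are classical or borrowed. The backward equation was used to characterise the Tracy--Widom laws by Bloemendal and Vir\'ag \cite{BV}. The splitting of the line at $\pm\sqrt t$ and the reversal of the drift in between appear in \cite{DV}. Matched expansions are a standard formal tool for exit problems \cite{MS}, and for anharmonic oscillators, where parabolic cylinder functions play the same role as here \cite{BW}.

Section 2 recalls the link with the Airy$_\beta$ process and introduces the scalings. Section 3 contains the a priori bounds and the construction of an approximate solution of the backward equation. The main theorems are stated and proved in Section 4. Two technical lemmas are proved in the Appendix.

\section{The diffusion and its scaling transformations}

We set
\[
\kappa:=\frac\beta2,\qquad\theta:=\frac2\beta,\qquad
L:=\partial_t+\theta\,\partial_x^2+(t-x^2)\,\partial_x .
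\]
We write $\PP_{a,x}$ for the law of the solution of (\ref{sde}) with $X_a=x\in(-\infty,+\infty]$, and $\tau\in(a,\infty]$ for its explosion time. The point $+\infty$ is an entrance boundary. Thus $X$ is finite on $(a,\tau)$ and continuous with values in $[-\infty,+\infty]$, and $X_\tau=-\infty$ if $\tau<\infty$.

\subsection{Explosions and the Airy$_\beta$ process}

Let $x_1>\dots>x_d$ have density proportional to
\begin{equation}\label{hermite}
\prod_{i<j}(x_i-x_j)^\beta\prod_ie^{-\beta x_i^2/4}.
\end{equation}
The only facts that we need from random matrix theory are the following.

\begin{thm}[\cite{RRV}, Theorems 1.1 and 1.2]\label{RRV}
As $d\to\infty$, the variables $d^{1/6}(x_k-2\sqrt d)$, $k\geq1$, converge jointly in distribution to limits $\lambda_k$. If $G_0:=1$ and $G_k(a):=\PP(\lambda_k>a)$, then
\begin{equation}\label{renewal}
G_k(a)=\EE_{a,\infty}\big[G_{k-1}(\tau);\,\tau<\infty\big],\qquad k\geq1.
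\end{equation}
\end{thm}

\noindent
For finite $x$, the function $a\mapsto\PP_{a,x}(\tau=\infty)$ is the distribution function of the spiked Tracy--Widom law with parameter $x$. This law describes the largest eigenvalue under a critical perturbation of rank one; see \cite{BV}.

\subsection{Scaling away from the equilibria}

For $t>0$ we use the variables
\[
n:=t^{3/2},\qquad z:=\frac{x}{\sqrt t},\qquad\delta:=(\beta n)^{-1/2},
\]
and we pass freely from $(t,x)$ to $(n,z)$. The well is at $z=1$ and the barrier at $z=-1$. By the chain rule,
\begin{equation}\label{A}
A:=t^{-1/2}L=(1-z^2)\,\partial_z+\frac Kn,\quad\mbox{with}\quad K:=\theta\,\partial_z^2-\frac z2\,\partial_z+\frac32\,n\,\partial_n .
\end{equation}
The cost of reaching the barrier is measured by
\[
\Phi(z):=z-\frac{z^3}3+\frac23=\frac{(1+z)^2(2-z)}3,
\]
which increases on $[-1,1]$ from $0$ to $4/3$. Since $\Phi'=1-z^2$ and $z\Phi'-3\Phi=-2(1+z)$, we have
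\begin{equation}\label{conj}
A\big(e^{-\kappa n\Phi}f\big)=e^{-\kappa n\Phi}\Big(-(1-z^2)\,\partial_z+2z-\kappa(1+z)+\frac Kn\Big)f .
\end{equation}
Note also that conjugation by $e^{-4\mu n/3}$ replaces $A$ with $A-2\mu$.

\subsection{Scaling at the equilibria}

Let $\ve\in\{-1,+1\}$. We centre $X$ at $\ve\sqrt t$ and apply the power scaling transformation of \cite{GO}, Section 2, with $\varphi'=\varphi^{-1/2}$:
\[
Y_s:=\sqrt\beta\;\frac{X_{\varphi(s)}-\ve\sqrt{\varphi(s)}}{\sqrt{\varphi'(s)}},\qquad\varphi(s):=(3s/2)^{2/3}.
\]
In other words, the new space variable $y$ is defined by $z=\ve+\delta y$, and $n=3s/2$. For some Brownian motion $\tilde B$,
\[
dY_s=2\,d\tilde B_s-2\ve Y_s\,ds-\delta\,(Y_s^2+\ve\kappa)\,ds+\frac\kappa2\,\delta^2\,Y_s\,ds .
\]
Since $\delta\to0$, this equation is asymptotically time-homogeneous. Its limit is an Ornstein--Uhlenbeck process, ergodic for $\ve=1$ and transient for $\ve=-1$. In terms of generators, (\ref{A}) gives, for any real $\mu$ and any $f=f(\delta,y)$,
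\begin{equation}\label{inner}
A\big(e^{-4\mu n/3}f\big)=2e^{-4\mu n/3}\Big(P_0+\delta P_1+\delta^2\Big(P_2-\frac{3\kappa}4\,\delta\,\partial_\delta\Big)\Big)f,
\end{equation}
where
\[
P_0:=\partial_y^2-\ve y\,\partial_y-\mu,\qquad P_1:=-\frac{y^2+\ve\kappa}{2}\,\partial_y,\qquad P_2:=\frac\kappa4\,y\,\partial_y .
\]
Hence the series $e^{-4\mu n/3}\delta^\rho\sum_{l\geq0}\delta^lf_l(y)$ is formally annihilated by $A$ if and only if, with $f_{-1}=f_{-2}=0$,
\begin{equation}\label{El}
P_0f_l+P_1f_{l-1}+\Big(P_2-\frac{3\kappa}4(\rho+l-2)\Big)f_{l-2}=0,\qquad l\geq0 .
\end{equation}
For later use we note that, since $\kappa n=1/(2\delta^2)$,
\begin{equation}\label{Philoc}
e^{-\kappa n\Phi(z)}=e^{-\kappa n\Phi(\ve)}\exp\Big(\frac{\ve y^2}2+\frac{\delta y^3}6\Big).
\end{equation}

\section{Preliminary study of the backward equation}

In view of (\ref{renewal}), we look for a solution of $Lw=0$ with prescribed values at $x=-\infty$. We first show that an approximate solution is enough, and then we construct one.

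We call a function {\sl regular} if, for some $t_1$, it is ${\rm C}^{1,2}$ on $[t_1,\infty)\times\R$ and continuous on $[t_1,\infty)\times[-\infty,\infty]$. We fix a smooth function $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\subsection{A priori bounds}

Let $\bar z$ be the point of $[-1,1]$ nearest to $z$. For $\mu\geq0$ set
\[
W(t,x):=e^{-\kappa n\Phi(\bar z)},\qquad W_\mu:=e^{-4\mu n/3}\,W .
\]
The proof of the next lemma is given in the Appendix.

\begin{lem}\label{lyap}
There is a regular function $h$ such that, for all large $t$ and all $x$,
\[
t^{-1}W\leq h\leq t^3W\qquad\mbox{and}\qquad Lh\leq-t^{-1/2}h .
\]
\end{lem}

\begin{prop}\label{verif}
Let $\mu\geq0$ and $M\geq2$. Let $G$ be a bounded measurable function and $w$ a regular function. Assume that, for some $p$, all large $t$ and all $x$,
\[
|w|\leq t^pW,\qquad|Lw|\leq t^{-M}W_\mu,\qquad|w(t,-\infty)-G(t)|\leq t^{-M}e^{-4\mu n/3}.
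\]
Then, for all large $a$ and all $x\in(-\infty,\infty]$,
\[
\big|\EE_{a,x}[G(\tau);\,\tau<\infty]-w(a,x)\big|\leq2a^{5-M}\,W_\mu(a,x).
\]
\end{prop}

\noindent{\bf Proof.}
By Lemma \ref{lyap} and It\^o's formula, the process $e^{2\sqrt t}h(t,X_t)$ stopped at $\tau$ is a nonnegative supermartingale. When $x=+\infty$, one starts at a time $a'>a$ and lets $a'\downarrow a$. The function $t^{-1}e^{\sqrt t}$ increases for $t\geq4$, and $W(t,-\infty)=1$. We deduce that, for large $a$ and $t\geq a$,
\begin{equation}\label{apriori}
\PP_{a,x}(\tau<\infty)\leq a^4W(a,x),\qquad
\EE_{a,x}\big[W(t,X_t);\,t<\tau\big]\leq a^4W(a,x)\,e^{\sqrt a-\sqrt t}.
\end{equation}
Both $w$ and $Lw$ are bounded on bounded time intervals. So It\^o's formula also gives, for $T>a$,
\[
w(a,x)=\EE_{a,x}\big[w(\tau,-\infty);\,\tau\leq T\big]+\EE_{a,x}\big[w(T,X_T);\,\tau>T\big]-\EE_{a,x}\int_a^{\tau\wedge T}Lw(t,X_t)\,dt .
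\]
We bound the three terms with (\ref{apriori}). The first differs from $\EE_{a,x}[G(\tau);\tau\leq T]$ by at most $a^{4-M}W_\mu(a,x)$. The second tends to $0$ as $T\to\infty$. The third is at most $a^4W_\mu(a,x)\int_a^\infty t^{-M}dt\leq a^{5-M}W_\mu(a,x)$ in absolute value.\hfill$\Box$

\subsection{Formal solutions away from the equilibria}

Let $\mathcal R$ be the algebra of real rational functions of $z$ which are finite at infinity and have no poles other than $\pm1$. Put
\[
\psi:=\frac1{1-z^2},\qquad\langle f\rangle:=-2\mathop{\rm Res}_{z=1}\,(f\psi),\quad f\in\mathcal R .
\]
Since $f\psi=O(z^{-2})$ at infinity, its two residues are opposite. Therefore $f\psi$ has a primitive in $\mathcal R$ if and only if $\langle f\rangle=0$. We have $\langle1\rangle=1$. From $(z\psi^j)'=2j\psi^{j+1}-(2j-1)\psi^j$ and $(\psi^j)'=2jz\psi^{j+1}$ we get
\begin{equation}\label{moments}
\langle\psi^j\rangle=4^{-j}\binom{2j}{j},\qquad\langle z\psi^j\rangle=0,\qquad j\geq1.
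\end{equation}

\begin{prop}\label{outer}
Let $\sigma=\pm1$ and $p,q\in\R$. Set $g:=|z-1|^p|z+1|^q$ and $\ell:=g'/g$. There are a unique $\alpha\in\R$ and a unique sequence $(u_m)$ in $\mathcal R$, with $u_0=1$, such that $n^\alpha g\sum_{m\geq0}u_mn^{-m}$ is formally annihilated by
\begin{equation}\label{Asigma}
\sigma(1-z^2)(\partial_z-\ell)+\frac Kn .
\end{equation}
The poles of $u_m$ have order at most $2m$. The operator (\ref{Asigma}) maps the sum truncated at $m=N$ to $n^{\alpha-N-1}g\,r_N$, where $r_N\in\mathcal R$ has poles of order at most $2N+2$.
\end{prop}

\noindent{\bf Proof.}
Let $Q:=\theta(\partial_z+\ell)^2-\frac z2(\partial_z+\ell)$. As $\ell=O(1/z)$ at infinity, $Q$ maps $\mathcal R$ into itself. It raises the order of the poles by at most two. The equations to be solved are
\[
\sigma u_{m+1}'=-\psi\,r_m,\quad\mbox{with}\quad r_m:=Qu_m+\frac32(\alpha-m)u_m,\qquad m\geq0 .
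\]
The $m$-th equation is solvable in $\mathcal R$ if and only if $\langle r_m\rangle=0$. It then determines $u_{m+1}$ up to an additive constant. For $m=0$ the condition reads $\alpha=-\frac23\langle Q1\rangle$. For $m\geq1$, adding a constant $c$ to $u_m$ adds $-\frac32mc$ to $\langle r_m\rangle$, so exactly one choice of the constant is admissible. The bound on the poles follows by induction. After truncation, the only term which is not cancelled is the one containing $r_N$.\hfill$\Box$\\

We apply this proposition twice, with $\mu\geq0$. First, $A-2\mu$ is of the form (\ref{Asigma}) with $\sigma=1$ and $(p,q)=(-\mu,\mu)$. Then $\ell=2\mu\psi$, and (\ref{moments}) gives $\alpha=-\theta\mu^2$. We obtain the formal solution of $AU=0$
\begin{equation}\label{U}
U_\mu:=e^{-4\mu n/3}\,\delta^{2\theta\mu^2}\,\Big|\frac{z+1}{z-1}\Big|^\mu\sum_{m\geq0}u_m(z)\,n^{-m},\qquad|z|>1 .
\end{equation}
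By uniqueness, $U_0=1$. Since the $u_m$ are rational, $U_\mu$ takes the same value at $z=-\infty$ and at $z=+\infty$.

Second, the operator in (\ref{conj}), minus $2\mu$, is of the form (\ref{Asigma}) with $\sigma=-1$ and $(p,q)=(\mu+\kappa-1,-\mu-1)$. We obtain another formal solution
\begin{equation}\label{V}
V_\mu:=e^{-4\mu n/3-\kappa n\Phi(z)}\,\delta^{r}\,(1-z)^{\mu+\kappa-1}(1+z)^{-\mu-1}\sum_{m\geq0}v_m(z)\,n^{-m},\qquad|z|<1,
\end{equation}
with $v_0=1$ and $v_m\in\mathcal R$. The exponent $r$ is identified in Proposition \ref{match}.

The coefficients of our expansions are the values at infinity of the logarithm of the series in (\ref{U}).

\begin{prop}\label{poly}
Let $\mu=k\kappa$, and define $s_m\in\mathcal R$ by $\theta\ln\sum_{m\geq0}u_mn^{-m}=\sum_{m\geq1}s_mn^{-m}$. Then $s_m(\infty)=R_m(k,\theta)$, where $R_m$ is a polynomial with rational coefficients, divisible by $k$ and of total degree at most $m+2$. The first two are
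\begin{equation}\label{R12}
R_1=-\frac k{24}\big(5\theta^2-9\theta+5+34k^2\big),\qquad
R_2=\frac{5k^2}{64}\big(11\theta^2-19\theta+11+25k^2\big).
\end{equation}
\end{prop}

\noindent{\bf Proof.}
The series $S:=\theta\ln U_\mu$ satisfies $(1-z^2)\partial_zS+n^{-1}\big(KS+(\partial_zS)^2\big)=0$. Set $s_0':=2k\psi$ and
\[
b_m:=\theta s_m''+\sum_{i+j=m}s_i's_j'-\frac z2\,s_m',\qquad m\geq0 .
\]
Identifying the powers of $n$, we get the first two relations below. The third holds because $s_{m+1}'$ has no residue:
\begin{equation}\label{rec}
s_1'=\psi\Big(\frac32k^2-b_0\Big),\qquad s_{m+1}'=\psi\Big(\frac32ms_m-b_m\Big),\qquad\langle s_m\rangle=\frac{2}{3m}\langle b_m\rangle,\qquad m\geq1 .
\end{equation}
Say that a function has degree at most $d$ if it is a polynomial in $(k,\theta)$ of total degree at most $d$, divisible by $k$, with coefficients in $\mathbb Q(z)$. Then $s_0'$ and $s_1'$ have degrees at most $1$ and $2$. Let $m\geq1$ and assume that $s_i'$ has degree at most $i+1$ for all $i\leq m$. Then $b_m$ has degree at most $m+2$. By (\ref{rec}), the same is true of $s_m$ and of $s_{m+1}'$. This proves the first assertion. For instance,
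\[
s_1=R_1+k\Big(\frac\psi2-\theta\psi^2\Big)-k^2z\Big(\frac{3\psi}2+\psi^2\Big),
\]
and (\ref{R12}) is computed from (\ref{rec}) and (\ref{moments}).\hfill$\Box$

\subsection{Formal solutions at the equilibria}

For $\nu\in\R$ let $H_\nu(y):=e^{y^2/4}D_{-\nu}(y)$, where $D$ is the parabolic cylinder function. When $\nu>0$,
\[
H_\nu(y)=\frac1{\Gamma(\nu)}\int_0^\infty s^{\nu-1}e^{-sy-s^2/2}\,ds .
\]
We use the following standard properties (see \cite{NIST}, Chap.~12). For all $\nu$,
\begin{equation}\label{ladder}
H_\nu'=-\nu H_{\nu+1},\qquad yH_\nu=H_{\nu-1}-\nu H_{\nu+1},\qquad H_\nu''-yH_\nu'=\nu H_\nu .
\end{equation}
Moreover, there are asymptotic expansions in powers of $y^{-2}$, which may be differentiated term by term:
\begin{equation}\label{Hasy}
H_\nu(y)\underset{y\to+\infty}{\sim}y^{-\nu}\,(1+\cdots),\qquad
H_\nu(y)\underset{y\to-\infty}{\sim}e^{y^2/2}\,|y|^{\nu-1}\Big(\frac{\sqrt{2\pi}}{\Gamma(\nu)}+\cdots\Big).
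\end{equation}
Given $\ve$ and $\mu\geq0$, define for $j\in\mathbb Z$
\[
F_j:=H_{\mu+j}\quad\mbox{if }\ve=1,\qquad F_j:=e^{-y^2/2}H_{\mu+1+j}\quad\mbox{if }\ve=-1 .
\]
In both cases (\ref{ladder}) shows that $P_0F_j=jF_j$, and that $yF_j$ and $F_j'$ are linear combinations of $F_{j-1}$ and $F_{j+1}$. The $F_j$ are nonzero, hence linearly independent. Let $\mathcal M_d$ be the span of the $F_j$ with $|j|\leq d$.

\begin{prop}\label{innerprop}
There exist $\rho\in\R$ and functions $f_l\in\mathcal M_{3l}$, with $f_0=F_0$, which satisfy (\ref{El}) for all $l$.
\end{prop}

\noindent{\bf Proof.}
Write $[f]$ for the coefficient of $F_0$ in $f$. For $f\in\mathcal M_d$, we have $f\in P_0\mathcal M_d$ if and only if $[f]=0$. Moreover $P_1\mathcal M_d\subset\mathcal M_{d+3}$ and $P_2\mathcal M_d\subset\mathcal M_{d+2}$.

The equation of index $0$ holds. As $P_1$ shifts $j$ by odd integers, $[P_1F_0]=0$, and the equation of index $1$ is solvable. The equation of index $2$ is solvable once we define $\rho$ by $\frac{3\kappa}4\rho=[P_1f_1+P_2f_0]$.

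Let $l\geq3$, and assume that the equations of index less than $l$ hold. They remain true if we add $cf_0$ to $f_{l-2}$ and $cf_1$ to $f_{l-1}$. This operation changes
\[
\Big[P_1f_{l-1}+\Big(P_2-\frac{3\kappa}4(\rho+l-2)\Big)f_{l-2}\Big]
\]
by $-\frac{3\kappa}4(l-2)c$. We choose $c$ so that the bracket vanishes, and we solve for $f_l\in\mathcal M_{3l}$. Each term is modified at most twice, so the construction defines a sequence.\hfill$\Box$\\

\noindent
We denote the resulting formal solution by
\begin{equation}\label{I}
I^\ve_\mu:=e^{-4\mu n/3}\,\delta^\rho\sum_{l\geq0}\delta^lf_l(y).
\end{equation}

\subsection{Matching}

Fix $\ve$, $\mu$ and one of the half-lines $y>0$, $y<0$. Let $\omega(y)$ be either $|y|^{-\ve\mu}$ or $e^{\ve y^2/2}|y|^{\ve\mu-1}$. Let $\mathcal E_\omega$ be the space of formal series $\omega(y)\sum_{i\leq d}e_iy^i$, where $d\in\mathbb Z$ is arbitrary. The operators $P_0,P_1,P_2$ act on $\mathcal E_\omega$. The following uniqueness statement is proved in the Appendix.

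\begin{lem}\label{unique}
Let $(\rho,(f_l))$ and $(\tilde\rho,(\tilde f_l))$ be two solutions of (\ref{El}) with values in $\mathcal E_\omega$, such that $f_0\neq0$ and $\tilde f_0\neq0$. Then $\rho=\tilde\rho$, and there is a constant $c$ such that $\tilde f_l=cf_l$ for all $l$.
\end{lem}

From now on $\mu\geq0$ is fixed and $\mu':=\mu+\kappa$. From left to right, we shall use the five formal solutions
\[
U_\mu,\qquad I^-_\mu,\qquad V_\mu,\qquad I^+_{\mu'},\qquad U_{\mu'} .
\]
Two consecutive ones are compared on one side of a point $z=\ve$, in the variables
\[
\xi:=\delta y^3,\qquad\zeta:=1/y,\qquad\mbox{for which}\qquad z-\ve=\xi\zeta^2,\quad n^{-1}=\beta\zeta^2(z-\ve)^2 .
\]
By the bound on the poles, $u_m(z)n^{-m}$ and $v_m(z)n^{-m}$ are equal to $\zeta^{2m}$ times an analytic function of $\xi\zeta^2$. The prefactors in (\ref{U}) and (\ref{V}) are expanded by Taylor's formula and (\ref{Philoc}). By (\ref{Hasy}) and the inclusion $f_l\in\mathcal M_{3l}$, the term $\delta^lf_l(y)$ has an asymptotic expansion equal to $\omega(y)\xi^l$ times a power series in $\zeta$. Thus each of the two solutions has a {\sl re-expansion}
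\begin{equation}\label{reexp}
e^{-4\nu n/3}\,\delta^{\rho}\,\omega(y)\,\Sigma(\xi,\zeta),\qquad\Sigma\in\R[[\xi,\zeta]],
\end{equation}
where $\nu=\mu$ if $\ve=-1$ and $\nu=\mu'$ if $\ve=1$. Only the terms of index at most $N$ in (\ref{U}), (\ref{V}) or (\ref{I}) contribute to the monomials of $\Sigma$ of total degree at most $N$. The weights $\omega$ and the constant terms are as follows.
\[
\begin{array}{c|c|c|c}
\mbox{zone}&\omega(y)&\Sigma(0,0),\mbox{ left solution}&\Sigma(0,0),\mbox{ right solution}\\ \hline
\ve=-1,\ y<0&|y|^\mu&U_\mu:\ 2^{-\mu}&I^-_\mu:\ \sqrt{2\pi}/\Gamma(\mu+1)\\
\ve=-1,\ y>0&e^{-y^2/2}\,y^{-\mu-1}&I^-_\mu:\ 1&V_\mu:\ 2^{\mu'-1}\\
\ve=+1,\ y<0&e^{y^2/2}\,|y|^{\mu'-1}&V_\mu:\ 2^{-\mu-1}&I^+_{\mu'}:\ \sqrt{2\pi}/\Gamma(\mu')\\
\ve=+1,\ y>0&y^{-\mu'}&I^+_{\mu'}:\ 1&U_{\mu'}:\ 2^{\mu'}
\end{array}
\]

\begin{prop}\label{match}
Set
\[
c_1:=\frac{\Gamma(\mu+1)}{2^{\mu}\sqrt{2\pi}},\qquad c_2:=2^{1-\mu'}c_1,\qquad c_3:=\frac{\Gamma(\mu')}{2^{\mu+1}\sqrt{2\pi}}\,c_2,\qquad
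c_4:=2^{-\mu'}c_3=\frac{\Gamma(\mu+1)\,\Gamma(\mu')}{2\pi\,4^{\mu+\mu'}} .
\]
In the list $U_\mu$, $c_1I^-_\mu$, $c_2V_\mu$, $c_3I^+_{\mu'}$, $c_4U_{\mu'}$, any two consecutive terms have the same re-expansion. Moreover, $r=2\theta\mu^2+2\mu+1$ in (\ref{V}).
\end{prop}

\noindent{\bf Proof.}
Re-expansion commutes with $\partial_y$, with $\delta\partial_\delta$, and with multiplication by $y$ and by $\delta$. Each monomial receives contributions from finitely many terms only. Hence every re-expansion (\ref{reexp}) is formally annihilated by $A$. When ordered in powers of $\delta$, it is a solution of (\ref{El}), with $\nu$ in place of $\mu$ and with values in $\mathcal E_\omega$. Its first term is nonzero because $\Sigma(0,0)\neq0$.

By Lemma \ref{unique}, the two re-expansions in each zone have the same exponent $\rho$ and are proportional. The table gives the ratios. Finally, at $\ve=-1$ the exponent is $2\theta\mu^2+\mu$ for $U_\mu$ and $r-\mu-1$ for $V_\mu$, and both are equal to that of $I^-_\mu$.\hfill$\Box$\\

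We now glue the five pieces together. A superscript $N$ means that a series is truncated after its term of index $N$.

\begin{prop}\label{glue}
Let $\mu\geq0$ and $M\geq2$. For every sufficiently large $N$ there is a regular function $w$ such that, for some $p$ and all large $t$,
\[
|w|\leq t^pW\qquad\mbox{and}\qquad|Lw|\leq t^{-M}W_\mu .
\]
On the set where $|z-1|\geq2\delta^{3/4}$ and $|z+1|\geq2\delta^{3/4}$, it is equal to
\[
w_0:=\begin{cases}U^N_\mu&\mbox{if }z<-1,\\ c_2V^N_\mu&\mbox{if }|z|<1,\\ c_4U^N_{\mu'}&\mbox{if }z>1.\end{cases}
\]
\end{prop}

\noindent{\bf Proof.}
Let $w_-:=c_1I^{-,N}_\mu$ and $w_+:=c_3I^{+,N}_{\mu'}$. Let $\chi_\ve:=\chi(\delta^{-3/4}|z-\ve|-1)$, which equals $\chi(\delta^{1/4}|y|-1)$. For large $t$ define
\[
w:=\chi_-w_-+\chi_+w_++(1-\chi_--\chi_+)\,w_0 .
\]
This function is regular. Below, $C$ denotes exponents which do not depend on $N$, whereas the constants implied by $O(\cdot)$ may do so. We call a term {\sl negligible} if it is $O(\delta^{N/4-C}W_\mu)$.

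{\sl Step a).} Assume that $|z-1|\geq\delta^{3/4}$ and $|z+1|\geq\delta^{3/4}$. In each of the three cases defining $w_0$, the exponential prefactor is exactly $W_\mu$, and the other prefactors are $O(\delta^{-C})$. An element of $\mathcal R$ with poles of order at most $2m$ is $O(\delta^{-3m/2})$, so its product with $n^{-m}$ is $O(\delta^{m/2})$. By Proposition \ref{outer}, $w_0=O(\delta^{-C}W_\mu)$ and $Aw_0$ is negligible.

{\sl Step b).} Assume that $|y|\leq2\delta^{-1/4}$ near $z=\ve$, and let $\nu$ be as in (\ref{reexp}). Then $\delta y^3$ is bounded, and (\ref{Hasy}) and (\ref{Philoc}) give
\begin{equation}\label{Fbound}
e^{-4\nu n/3}F_j(y)=O\big((1+|y|)^{|j|+\nu}\,W_\mu\big).
\end{equation}
Hence $w_\ve=O(\delta^{-C}W_\mu)$. By (\ref{inner}) and (\ref{El}),
\[
Aw_\ve=e^{-4\nu n/3}\delta^{\rho+N+1}(g_1+\delta g_2),\quad\mbox{with}\quad g_1,g_2\in\mathcal M_{3N+3}.
\]
Since $\delta(1+|y|)^3=O(\delta^{1/4})$, this is negligible by (\ref{Fbound}).

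{\sl Step c).} Assume that $\delta^{-1/4}\leq|y|\leq2\delta^{-1/4}$, so that $\xi$ and $\zeta$ are both of order $\delta^{1/4}$. By Proposition \ref{match}, the re-expansions of $w_\ve$ and $w_0$ agree up to total degree $N$. That of $w_0$ is a convergent series, and that of $w_\ve$ is a finite sum of asymptotic series in $\zeta$. Both may be differentiated in $y$. Therefore $\Delta:=w_\ve-w_0$ satisfies
\[
|\Delta|+|\partial_y\Delta|=O\big(\delta^{N/4}\,|y|\,e^{-4\nu n/3}\delta^\rho\omega(y)\big).
\]
This is negligible, by (\ref{Philoc}) and the list of the weights $\omega$. In this zone $w=w_0+\chi_\ve\Delta$, so that
\[
Aw=\chi_\ve\,Aw_\ve+(1-\chi_\ve)\,Aw_0+\Delta\,A\chi_\ve+4\,\partial_y\chi_\ve\,\partial_y\Delta .
\]
The function $\partial_y\chi_\ve$ is bounded, and so is $A\chi_\ve$, by (\ref{inner}). Thus $Aw$ is negligible here too.

We have shown that $w=O(\delta^{-C}W_\mu)$ and $Lw=O(\sqrt t\,\delta^{N/4-C}W_\mu)$ uniformly in $x$. Since $\delta=\beta^{-1/2}t^{-3/4}$, it remains to take $N$ large.\hfill$\Box$

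\section{Asymptotic behaviour of the tails}

\subsection{The points of the Airy$_\beta$ process}

Recall that $\Gamma_{k,\beta}$ is defined in (\ref{lead}), and that the polynomials $R_m$ are given by Proposition \ref{poly}.

\begin{thm}[Tails]\label{main}
For every $\beta>0$, $k\geq1$ and $N\geq0$, as $a\to\infty$,
\begin{equation}\label{mainformula}
\PP(\lambda_k>a)=\frac{\Gamma_{k,\beta}}{(4\beta a^{3/2})^{\beta k^2/2}}\,
\exp\Big(-\frac23k\beta a^{3/2}+\frac\beta2\sum_{m=1}^N\frac{R_m(k,2/\beta)}{a^{3m/2}}+O\big(a^{-3(N+1)/2}\big)\Big).
\end{equation}
In particular (\ref{BN}) holds with the polynomials $R_m(1,\cdot)$, which have rational coefficients and degree at most $m+1$.
\end{thm}

\begin{thm}[Densities]\label{density}
The law of $\lambda_k$ has a density $p_k$ and, for every $N\geq0$, as $a\to\infty$,
\[
\frac{p_k(a)}{\PP(\lambda_k>a)}=k\beta\sqrt a+\frac{3\beta}{4a}\Big(k^2+\sum_{m=1}^N\frac{m\,R_m(k,2/\beta)}{a^{3m/2}}+O\big(a^{-3(N+1)/2}\big)\Big).
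\]
In particular, the Tracy--Widom $\beta$ density satisfies
\[
p_1(a)=\frac{\Gamma(1+\beta/2)}{\pi\,(4\beta)^{\beta/2}}\;a^{\frac12-\frac{3\beta}4}\,e^{-\frac23\beta a^{3/2}}\big(1+O(a^{-3/2})\big).
\]
\end{thm}

\begin{rem}
{\rm For $k=1$, (\ref{R12}) gives $-\frac1{24}(5\theta^2-9\theta+39)$ and $\frac5{64}(11\theta^2-19\theta+36)$, which are the first two polynomials predicted in \cite{BN}. We do not compare (\ref{rec}) with the algorithm of \cite{BN} beyond this order. For $\beta=2$ and $k=1$ we recover the known expansion (see \cite{BBD})
\[
\frac{e^{-\frac43a^{3/2}}}{16\pi a^{3/2}}\Big(1-\frac{35}{24a^{3/2}}+\frac{3745}{1152a^3}+\cdots\Big).
\]
The dependence on $k$ can be tested on the decimation identity between the orthogonal and symplectic ensembles \cite{FR}. It implies that $\lambda_2$ for $\beta=1$ has the law of $2^{2/3}\lambda_1$ for $\beta=4$. For both variables, (\ref{mainformula}) gives the tail
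\[
\frac{1}{128\pi a^3}\exp\Big(-\frac43a^{3/2}-\frac{143}{24a^{3/2}}+\frac{585}{32a^3}+\cdots\Big).
\]}
\end{rem}

\noindent{\bf Proof of Theorem \ref{main}.}
Let $C_0:=1$ and $C_k:=c_4C_{k-1}$, where $c_4$ is computed with $\mu=(k-1)\kappa$. Since $\sum_{j=1}^k(2j-1)=k^2$, we have $C_k=4^{-\kappa k^2}\Gamma_{k,\beta}$ for $k\geq1$. Write $U^N_\mu(t)$ for the common value of $U^N_\mu$ at $x=\pm\infty$.

We prove by induction on $k\geq0$ the following statement: for every $M$ and every sufficiently large $N$,
\begin{equation}\label{induction}
\big|G_k(t)/C_k-U^N_{k\kappa}(t)\big|\leq t^{-M}e^{-\frac43k\kappa t^{3/2}}\quad\mbox{for all large }t .
\end{equation}
For $k=0$ this is clear, because $G_0=U_0=1$. Assume that it holds for $k-1$, and let $\mu:=(k-1)\kappa$ and $M\geq2$. For $N$ large, let $w$ be the function of Proposition \ref{glue}. Then
\[
w(t,-\infty)=U^N_{(k-1)\kappa}(t)\qquad\mbox{and}\qquad w(t,+\infty)=c_4U^N_{k\kappa}(t).
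\]
By the induction hypothesis, Proposition \ref{verif} applies with $G=G_{k-1}/C_{k-1}$. We take $x=+\infty$ and use (\ref{renewal}). This gives, for large $a$,
\[
\big|G_k(a)/C_{k-1}-c_4U^N_{k\kappa}(a)\big|\leq2a^{5-M}e^{-\frac43k\kappa a^{3/2}} .
\]
Since $M$ is arbitrary, (\ref{induction}) holds for $k$.

Finally, by (\ref{U}),
\[
U^N_{k\kappa}(a)=(\beta a^{3/2})^{-\kappa k^2}\,e^{-\frac23k\beta a^{3/2}}\sum_{m=0}^Nu_m(\infty)\,a^{-3m/2}.
\]
So (\ref{induction}) says that $G_k(a)$, divided by the right hand side of (\ref{lead}), has the asymptotic expansion $\sum_mu_m(\infty)a^{-3m/2}$. Taking logarithms and applying Proposition \ref{poly}, we get (\ref{mainformula}). The bound on the degree holds because $R_m/k$ has total degree at most $m+1$.\hfill$\Box$\\

\noindent{\bf Proof of Theorem \ref{density}.}
We use log-concavity, as observed in this setting by Baslingker and Krishnapur \cite{BK}. The density (\ref{hermite}) is log-concave on the convex set $\{x_1>\dots>x_d\}$. Log-concavity of measures is preserved by affine images and by weak limits. Moreover, a log-concave law on $\R$ is either a point mass or has a log-concave density (see \cite{Bo}). By Theorem \ref{main}, $\lambda_k$ is unbounded above. Hence it has a log-concave density $p_k$, which is nonincreasing near $+\infty$. For large $a$ and $0<s\leq1$ we thus have
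\[
\frac{G_k(a)-G_k(a+s)}s\leq p_k(a)\leq\frac{G_k(a-s)-G_k(a)}s .
\]
Let $N\geq1$ and let $\hat G$ be the right hand side of (\ref{mainformula}) without its error term. Take $s:=a^{-3N/4}$. On $[a-s,a+s]$ we have $G_k-\hat G=O(s^2\hat G(a))$ and $\hat G''=O(a\hat G(a))$. Both difference quotients are therefore equal to $-\hat G'(a)+O(as\hat G(a))$. It follows that
\[
\frac{p_k(a)}{G_k(a)}=-(\ln\hat G)'(a)+O\big(a^{1-3N/4}\big).
\]
Since $N$ is arbitrary, the result follows.\hfill$\Box$

\subsection{The spiked law}

The estimate of Proposition \ref{verif} is uniform in the starting point. When this point is fixed, the particle starts between the barrier and the well, and the tail is governed by $V_0$.

\begin{thm}[Spiked law]\label{spiked}
For every $\beta>0$, uniformly for $x$ in compact subsets of $\R$, as $a\to\infty$,
\[
\PP_{a,x}(\tau<\infty)=\frac{2^{1-\beta/2}}{\sqrt{2\pi\beta}}\;a^{-3/4}\,
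\exp\Big(-\frac\beta3a^{3/2}-\frac\beta2ax+\frac\beta6x^3\Big)\big(1+O(a^{-1/2})\big).
\]
\end{thm}

\noindent{\bf Proof.}
Apply Propositions \ref{glue} and \ref{verif} with $\mu=0$, $G=1$ and $M=7$. At time $a$ we have $z=O(a^{-1/2})$, so that
\[
\PP_{a,x}(\tau<\infty)=c_2V_0^N(a,x)+O\big(a^{-2}e^{-\kappa n\Phi(z)}\big).
\]
By Proposition \ref{match}, $c_2=2^{1-\kappa}/\sqrt{2\pi}$ and $r=1$. Hence $V_0^N(a,x)=\delta\,e^{-\kappa n\Phi(z)}(1+O(a^{-1/2}))$. We conclude by substituting $\delta=\beta^{-1/2}a^{-3/4}$ and $n\Phi(z)=\frac23a^{3/2}+ax-\frac13x^3$.\hfill$\Box$

\section{Appendix}

{\bf Proof of Lemma \ref{lyap}.}
Let $\eta:=\theta/2$. We take $h:=h_1+h_2+h_3$, where
\begin{align*}
h_1&:=\delta\,\chi\Big(\frac{z+1}\delta+1\Big)\Big(1-\frac1z\Big),\\
h_2&:=\Big(1-\chi\Big(\frac{z+1}\eta+2\Big)\Big)\,\chi\Big(\frac{z-1}\delta+7\Big)\,\frac{e^{-\kappa n\Phi(z)}}{(1-z)^2},\\
h_3&:=\delta^{-3}e^{-4\kappa n/3}.
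\end{align*}
The function $h_1$ vanishes for $z\geq-1$, and $h_2$ vanishes outside $[-1-2\eta,1-6\delta]$. So $h$ is regular. In what follows $t$ is large and $c,C$ are positive constants.

{\sl Step a).} We compare $h$ with $W$. Since $\Phi\geq0$ on $(-\infty,1]$, we have $h\leq C\delta^{-3}W$. Conversely, $h_1\geq\delta W$ for $z\leq-1-\delta$. By (\ref{Philoc}), we also have $h_2\geq cW$ for $-1-\delta\leq z\leq1-7\delta$, and $h_3\geq cW$ for $z\geq1-7\delta$. As $\delta=\beta^{-1/2}t^{-3/4}$, we get $t^{-1}W\leq h\leq t^3W$.

{\sl Step b).} We compute $Ah_i$ where the cut-off factors are equal to one. For $z\leq-1-\delta$ we have $z^{-2}-1\leq-\delta$ and $h_1\leq2\delta$, so (\ref{A}) gives
\[
Ah_1=\delta\,(z^{-2}-1)+O(\delta^3)\leq-\frac\delta4\,h_1 .
\]
For $-1-\eta\leq z\leq1-7\delta$, (\ref{conj}) gives
\[
\frac{Ah_2}{h_2}=-2-\kappa(1+z)+\frac{6\theta}{n(1-z)^2}-\frac{z}{n(1-z)}\leq-2+\frac12+\frac{12}{49}+\frac1n\leq-1 .
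\]
Finally, $Ah_3=\big(-2\kappa+\frac9{4n}\big)h_3\leq-\kappa h_3$ everywhere.

{\sl Step c).} We show that $Ah+\frac\delta8h\leq0$. Outside the three zones where a cut-off factor varies, this follows from Step b). In each of these zones, the error made by one function is absorbed by another one.
\begin{itemize}
\item[i)] For $-1-2\eta\leq z\leq-1-\eta$ we have $\Phi\geq c$, hence $|Ah_2|+h_2\leq Ce^{-cn}$. On the other hand, $Ah_1+\frac\delta8h_1\leq-\delta^2/8$.
\item[ii)] For $-1-\delta\leq z\leq-1$, (\ref{inner}) gives $|Ah_1|+h_1\leq C\delta$. On the other hand, $Ah_2+\frac\delta8h_2\leq-h_2/2\leq-c$.
\item[iii)] For $1-7\delta\leq z\leq1-6\delta$, (\ref{inner}) and (\ref{Philoc}) give $|Ah_2|+h_2\leq C\delta^{-2}e^{-4\kappa n/3}=C\delta h_3$. On the other hand, $Ah_3+\frac\delta8h_3\leq-\kappa h_3/2$.
\end{itemize}
Therefore $Lh=\sqrt t\,Ah\leq-ct^{-1/4}h\leq-t^{-1/2}h$ for large $t$.\hfill$\Box$\\

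\noindent{\bf Proof of Lemma \ref{unique}.}
Call {\sl degree} of a nonzero element $\omega\sum e_iy^i$ of $\mathcal E_\omega$ the largest $i$ such that $e_i\neq0$. A direct computation gives
\[
P_0(\omega y^i)=\mp\ve\,i\,\omega y^i+{\rm const}\cdot\omega y^{i-2},
\]
with the upper sign if $\omega=|y|^{-\ve\mu}$ and the lower sign otherwise. Thus $P_0$ preserves every nonzero degree, and it maps an element of degree $0$ to zero or to an element of negative degree. This has two consequences. First, every nonzero element of the kernel has degree $0$, so the kernel has dimension at most one. Second, no element of degree $0$ lies in the range of $P_0$.

Since $P_0f_0=P_0\tilde f_0=0$, we may multiply the second solution by a constant and assume that $\tilde f_0=f_0$. The equations of index $1$ then give $\tilde f_1=f_1+cf_0$ for some $c$. We subtract the equations of index $2$ and use $P_1f_0=-P_0f_1$. This yields
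\[
P_0\big(\tilde f_2-f_2-cf_1\big)=\frac{3\kappa}4(\tilde\rho-\rho)\,f_0 .
\]
As $f_0$ has degree $0$, it is not in the range of $P_0$, and so $\tilde\rho=\rho$.

Suppose now that the two sequences differ, and let $j\geq1$ be the first index at which they do. Then $(\tilde f_{j+l}-f_{j+l})_{l\geq0}$ solves (\ref{El}) with exponent $\rho+j$, and its first term is nonzero. This contradicts the uniqueness of the exponent, which we have just proved.\hfill$\Box$

\end{document}
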